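\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Mf}{M_{\operatorname{full}}}
\newcommand{\dist}{\operatorname{dist}}

\title[Spherical means on metabelian groups]{On the spherical maximal function on metabelian nilpotent groups}
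\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the full maximal function associated to horizontal spherical means is bounded on $L^p$, for $p\ge2$ and for some $p<2$, on every metabelian nilpotent Lie group, when the spheres lie in a space of dimension at least four. The step is arbitrary and no nondegeneracy is assumed. The bounds depend only on $p$ and the step, and $p\ge 2$ is exactly the range valid in all steps. A pointwise ergodic theorem follows. The main estimate is a gain of more than half a derivative in the radius for spherical means in a polynomial magnetic field, uniformly in the field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Stein \cite{St} showed in 1976 that the supremum of the averages over all spheres centred at a point is bounded on $L^p(\R^d)$, $d\ge3$, precisely when $p>d/(d-1)$. Bourgain \cite{Bo} settled the planar case. Motivated by ergodic theory, Nevo and Thangavelu \cite{NeT} posed the same problem for horizontal spheres in the Heisenberg group $\mathbb H^n$. For $n\ge2$ the sharp range was found by M\"uller and Seeger \cite{MS} and by Narayanan and Thangavelu \cite{NaT}. Bagchi, Hait, Roncal and Thangavelu \cite{BHRT} then treated the lacunary operator and proved sparse bounds, which were sharpened in \cite{RSS}.

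More recently, Ryu and Seeger \cite{RyS} obtained Stein's range on all groups of step two with horizontal dimension $d\ge3$, and Li, Song, Wang and Wang \cite{LSWW} dealt with $\mathbb H^1$; see also the survey \cite{RoS}. In higher step the lacunary operator is bounded for all $p>1$ by work of Govindan Sheri, Hickman and Wright \cite{GHW}. For that operator any positive amount of smoothing suffices. The full operator calls for more than half a derivative, and we know of no published bound for it beyond step two. In this paper we prove such a bound in arbitrary step.

Let $G$ be a connected, simply connected nilpotent Lie group with Lie algebra $\fg$. Given $X_1,\dots,X_d\in\fg$, let
$$
A_rf(g)=\int_{S^{d-1}}f\big(g\exp(r\,\omega\cdot X)\big)\,d\sigma(\omega),\qquad \Mf f=\sup_{r>0}|A_rf|,
$$
where $\sigma$ is the normalised surface measure. We say that $G$ is \emph{metabelian} if $[\fg,\fg]$ is abelian. Every group of step at most three is metabelian. The jet groups $J^k(\R^n)$ and the free metabelian groups are examples of every step.

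\begin{thm}\label{thm:main}
For every $s\ge1$ there is $p_s<2$ with the following property. If $G$ is metabelian of step at most $s$, $d\ge4$ and $X_1,\dots,X_d\in\fg$, then
$$
\|\Mf f\|_{L^p(G)}\le C(p,s)\|f\|_{L^p(G)},\qquad p_s<p\le\infty .
$$
The constant does not depend on $G$, on $d$ or on the $X_i$.
\end{thm}

The same inequality holds for every measure preserving action of $G$, and we obtain an extension of the ergodic theorem of \cite{NeT}.

\begin{cor}\label{cor:erg}
Assume in addition that the $X_i$ generate $\fg$, and let $G$ act measurably on a standard probability space, preserving the measure. If $f\in L^p$, $p_s<p<\infty$, then as $r\to\infty$ the means $A_rf$ converge almost everywhere to the conditional expectation of $f$ with respect to the invariant sets.
\end{cor}

An elementary example shows that no $p<2$ works for all steps.

\begin{prop}\label{prop:sharp}
Let $s\ge5$. If $\Mf$ is bounded on $L^p$ of the free metabelian group of step $s$ with generators $X_1,\dots,X_d$, $d\ge 4$, then $p\ge2-\frac1{s-4}$.
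\end{prop}

The Fourier transform on $[G,G]$ turns $A_r$ into a spherical mean in a magnetic field. For a polynomial map $\ba:\R^d\to\R^d$ put
$$
\Phi(x,y)=\int_0^1\ba(x+t(y-x))\cdot(y-x)\,dt,\qquad
\cA_rf(x)=\int e^{i\Phi(x,x+r\omega)}f(x+r\omega)\,d\sigma(\omega).
$$
Theorem \ref{thm:main} is a consequence of the following estimate.

\begin{thm}\label{thm:mag}
Let $d\ge4$ and $m\ge0$. There is $c>0$ such that, for $\chi\in C_c^\infty((\frac12,4))$ and all $\ba$ of degree at most $m$,
$$
\int_{\R^d}\|\chi(r)\cA_rf(x)\|^2_{H^{1/2+c}(dr)}\,dx\le C(d,m,\chi)\|f\|_2^2 .
$$
\end{thm}

\begin{rem}
Our results do not cover $d=2,3$ or groups which are not metabelian. The proof is by contradiction and gives no value for $p_s$. In step two the optimal range is that of \cite{RyS}.
\end{rem}

\textbf{Outline of the proofs.} In high step the phase $\Phi$ can be very degenerate, and we make no use of Fourier integral operator theory. We first show that the relevant operator norm is almost attained on iterated kernels, which are definable in an o-minimal structure. A definable function of high frequency lives near boundedly many hypersurfaces, so oscillation can be replaced by a sublevel set condition. This step combines two known ideas: the iteration of $T^*T$, as in Christ \cite{Ch} and Ricci and Stein \cite{RS2}, and the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} for scalar integrals.

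A Schur test gives half a derivative for the sublevel set operator, up to a logarithm. If nothing more were true, that test would be almost sharp at a typical point. We record the consequences in a valued field with derivations, in the spirit of Robinson's asymptotic numbers \cite{LR}, and find a contradiction by algebra. For large magnetic fields we use that a polynomial in $(x,y)$ has finite rank while $|x-y|^{-2}$ does not. For the other fields we degenerate the spheres to the complex null cone.

\textbf{Structure of the paper.} Section \ref{sec:L2} reduces Theorem \ref{thm:mag} to a sublevel set estimate, proved in Section \ref{sec:sub}. Section \ref{sec:cont} recalls the continuity property of $A_r$. The results on the maximal function are deduced in Section \ref{sec:bound}.

\section{$L^2$ estimates for the spherical means}\label{sec:L2}

\subsection{The phase}
Throughout, $v=y-x$, $r=|v|$ and $\omega=v/r$. Let $B$ be the skew matrix $B_{ik}=\partial_i\ba_k-\partial_k\ba_i$, which we identify with a closed $2$-form. Differentiating $\Phi$ gives
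\begin{equation}\label{eq:pq}
\begin{aligned}
\bp(x,y)&:=\nabla_x\Phi+\ba(x)=\int_0^1t\,B(y-tv)v\,dt,\\
\bq(x,y)&:=\nabla_y\Phi-\ba(y)=\int_0^1(1-t)B(y-tv)v\,dt .
\end{aligned}
\end{equation}
With $\cE=(x-y)\cdot\nabla_x$ we have
\begin{equation}\label{eq:id}
\bp\cdot v=\bq\cdot v=0,\quad \partial_{y_k}\bp_i=\partial_{x_i}\bq_k,\quad \cE\bq=\bp,\quad(\cE+1)\bp=B(x)v .
\end{equation}
The last two identities are seen by expanding $B$ in homogeneous parts around $y$. The Lie derivative along $\cE$ multiplies the part of degree $k$ by $k+2$. Since $B$ is closed, Cartan's formula gives
\begin{equation}\label{eq:cartan}
B(x)(y-x)\equiv0\text{ in $x$, for some $y$}\quad\Longrightarrow\quad B=0 .
\end{equation}
All this holds for closed polynomial $2$-forms over any field of characteristic zero.

\subsection{Definable functions}
\emph{Definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. We use the following facts; see \cite{DM}. Semialgebraic functions and the logarithm are definable, as is anything obtained from definable objects by a first order formula, such as derivatives and distance functions. For each $k$, a definable function is $C^k$ and of locally constant sign outside a closed definable null set. The sets of a definable family have boundedly many connected components. In particular, the restriction of a definable function to a line or a circle has $O(1)$ intervals of monotonicity. We also need a consequence of \cite[Theorem 1.3]{CM}: if $F(x,u)$ is semialgebraic and integrable in $u$ for each $x$, then $\int F(x,u)\,du$ is definable.

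Our objects vary in definable families, whose parameters include a frequency $\tau$ and the coefficients of $\ba$. Implicit constants may depend on the family but not on the parameters.

\begin{lem}\label{lem:markov}
Let $h$ be definable on $\R^n$ and $N\ge1$. There is a closed null set $\cS$, definable uniformly in the parameters, such that if the ball $U$ of radius $2\varrho$ about $y$ misses $\cS$, then
$$
|\partial^\alpha h(y')|\lesssim\varrho^{-|\alpha|}\frac1{|U|}\int_U|h|,\qquad |y'-y|\le\varrho,\quad|\alpha|\le N .
$$
If $n=1$, then $\cS$ has $O(1)$ points.
\end{lem}

\begin{proof}
Choose $\cS$ so that, away from it, $h$ is $C^{N+1}$ and $h$ and its derivatives up to that order have locally constant sign. On $U$ the function $|h|$ is monotone in each variable, so its value at a point is at most its values on an orthant at that point. This gives the case $\alpha=0$ on the ball of radius $3\varrho/2$. Next, $\partial_i\partial^\alpha h$ is monotone in the $i$th variable, so it is bounded by difference quotients of $\partial^\alpha h$. We conclude by induction, shrinking the ball slightly each time.
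\end{proof}

\subsection{A sublevel set estimate}
Given definable functions $\phi(y)$ and $\psi(x,r)$, set
$$
\Theta(x,y)=\Phi(x,y)+\phi(y)-\psi(x,r),
$$
$$
\xi=\nabla\phi(y)+\ba(y),\qquad\zeta=(\nabla_x\psi)(x,r)+\ba(x),\qquad\lambda=(\partial_r\psi)(x,r).
$$
For $\tau\ge2$ let $I$ be the set of pairs $(x,y)$ such that $\phi$ is $C^1$ near $y$, $\psi$ is $C^1$ near $(x,r)$, and
$$
|y|\le1,\qquad\tfrac14\le r\le5,\qquad|\Theta|\le10,\qquad|\xi|\ge\tau,\qquad|\lambda|\ge\tau .
$$
For $I'\subset I$ we write $\|I'\|$ for the norm of
$$
f\mapsto\int\mathbf 1_{I'}(x,x+r\omega)f(x+r\omega)\,d\sigma(\omega),\qquad L^2(\R^d)\to L^2(dx\,dr).
$$

\begin{prop}\label{prop:sub}
Fix $d\ge4$, $m$ and $N_0$. There is $c>0$ such that $\|I\|\le C\tau^{-1/2-c}$ whenever $\ba$ has degree at most $m$ and coefficients bounded by $\tau^{N_0}$. Here $C$ depends on the definable family containing $(\phi,\psi)$, but $c$ does not.
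\end{prop}

\subsection{Proof of Theorem \ref{thm:mag}, assuming Proposition \ref{prop:sub}}\

\emph{Step 1: localisation.} Let $N$ be large. Let $\kappa$ be an even, piecewise polynomial $C^N$ function, supported in $[-\frac18,\frac18]$ and orthogonal to polynomials of degree less than $N$, with $\widehat\kappa(1)\ne0$. A high derivative of a $B$-spline will do. Let $\chi_0$ be piecewise polynomial and $C^N$, equal to $1$ on $[\frac12,4]$ and supported in $[\frac14,5]$. Put $\kappa_\tau=\tau\kappa(\tau\,\cdot)$ and
$$
Tf=\kappa_\tau*\kappa_\tau*(\chi_0\cA f),
$$
with convolution in $r$. By Plancherel's theorem in $r$, it suffices to prove $\|T\|\lesssim\tau^{-1/2-c'}$ for large $\tau$ and some $c'>0$.

The kernel of $T$ lives in $|x-y|\le5$ and our class of potentials is translation invariant, so we may restrict $T$ to functions supported in the unit ball. Adding a gradient to $\ba$ does not change the norm. We may therefore assume that the coefficients of $\ba$ are $O(\|B\|)$, where $\|B\|$ is the size of the largest coefficient of $B$.

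For fixed $r$ the kernel of $T$ is $e^{i\Phi}$ times an amplitude of $C^1$ norm $O(\tau^2)$. By \eqref{eq:pq}, the mixed Hessian of $\Phi$ equals $B/2$ on the diagonal, so $\Phi$ has a mixed coefficient of size $\gtrsim\|B\|$. The standard $TT^*$ and van der Corput estimate for polynomial phases \cite{RS1} gives $\|T\|\lesssim\tau^2\|B\|^{-\delta}$, with $\delta=\delta(d,m)>0$. Hence we may assume that the coefficients of $\ba$ are at most $\tau^{N_0}$, with $N_0=N_0(d,m)$. Let $c$ be given by Proposition \ref{prop:sub} for $2N_0$. It does not depend on $N$.

\emph{Step 2: removing the exponential.} For $F$ on $\R^d\times\R$ supported in $|y|\le1$, let
$$
\widetilde\cA F(x,r,u)=\int F\big(x+r\omega,u+\Phi(x,x+r\omega)\big)\,d\sigma(\omega),
$$
$$
\widetilde TF=\Psi^2\big(\kappa_\tau*\kappa_\tau*(\chi_0\widetilde\cA\,\Psi^2F)\big),
$$
where $\Psi$ is convolution with $\kappa$ in $u$. At the $u$-frequency $\eta$, this is $\widehat\kappa(\eta)^4$ times the operator $T$ for $\eta\ba$, which depends continuously on $\eta$. Thus $\|T\|\lesssim\|\widetilde T\|$. The kernel of $\widetilde T$ is semialgebraic in all variables and parameters.

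\emph{Step 3: definable test functions.} We claim that if $F$, $\Psi F$, $\widetilde TF$ and $\Psi\widetilde TF$ lie in a definable family, then
\begin{equation}\label{eq:test}
\|\widetilde TF\|_2\lesssim\tau^{-1/2-c/2}\|F\|_2 .
\end{equation}
Normalise $\|F\|_2=1$ and let $H=\widetilde TF/\|\widetilde TF\|_2$, so that
\begin{equation}\label{eq:pair}
\|\widetilde TF\|_2=\big\langle\kappa_\tau*(\chi_0\widetilde\cA\,\Psi^2F),\ \kappa_\tau*\Psi^2H\big\rangle .
\end{equation}
Let $R=\tau^\varepsilon$ with $\varepsilon$ small. Apply Lemma \ref{lem:markov} to $F(y,\cdot)$ with $\varrho=R$, and use the vanishing moments of $\kappa$. Up to an error $O(R^{-N})$ in $L^2$, the function $\Psi F$ is a sum of $O(1)$ definable functions $F_i$, with $|F_i|\le|\Psi F|$, each supported in a set $|u+\phi_i(y)|\le2R$ with $\phi_i$ definable. Moreover,
$$
\Psi F_i(y,u)=\int_{|u'|\le2R}F_i(y,u'-\phi_i(y))\,\kappa(u+\phi_i(y)-u')\,du' .
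$$
The same applies to $H$. By Cauchy--Schwarz in $u'$, at the cost of a factor $O(R)$ we may replace $\Psi^2F$ and $\Psi^2H$ in \eqref{eq:pair} by
$$
f(y)\kappa(u+\phi(y))\qquad\text{and}\qquad g(x,r)\kappa(u+\psi(x,r)),
$$
where $f,g,\phi,\psi$ are definable and $\|f\|_2=\|g\|_2=1$.

Now put $\tau'=\tau/R$ and $\varrho=1/\tau'$. Let $\cS\subset\R^d$ be the union of the sets of Lemma \ref{lem:markov} for $f$, $\phi$, the components of $\xi$, and $|\xi|-\tau'$. Define
$$
L=\{|\xi|\ge\tau'\}\cup\{\dist(\cdot,\cS)\le2\varrho\}.
$$
Fix $x,u,\omega$ and consider
$$
r\mapsto\chi_0(r)f(y)\kappa(u+\Phi(x,y)+\phi(y)),\qquad y=x+r\omega .
$$
The argument of $\kappa$ has derivative $\omega\cdot\xi(y)$. Suppose that the interval of radius $1/\tau$ about $r$ contains a point with $y\notin L$. By Lemma \ref{lem:markov}, the $N$th derivative of our function on that interval is at most $C\varrho^{-N}$ times the average of $|f|$ over the ball of radius $3\varrho$ about $x+r\omega$. It vanishes unless $|u+\Phi+\phi|\le2$ at $r$. So such $r$ contribute $O(R^{-N})$ in $L^2$ to the convolution with $\kappa_\tau$. For all other $r$ we may replace $f$ by $f\mathbf 1_L$.

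Likewise, Lemma \ref{lem:markov} in the variable $r$ gives finite sets $\cS_x$, and allows us to restrict $g$ to
$$
K=\{|\lambda|\ge\tau'\}\cup\{\dist(r,\cS_x)\le2\varrho\}.
$$
Take absolute values and integrate in $u$. Up to $O(R^{-N})$, the pairing is bounded by a multiple of an average, over translates of $g\mathbf 1_K$ and $\psi$ in $r$, of
$$
\int_{1/4}^5\iint|f\mathbf 1_L|(y)\,|g\mathbf 1_K|(x,r)\,\mathbf 1_{\{|\Theta(x,y)|\le1\}}\,d\sigma(\omega)\,dx\,dr,\qquad y=x+r\omega .
$$
On $L\cap\{|\xi|<\tau'\}$ add $2\tau'\dist(y,\cS)$ to $\phi$, and on $K\cap\{|\lambda|<\tau'\}$ add $2\tau'\dist(r,\cS_x)$ to $\psi$. This changes $\Theta$ by at most $8$, and now $|\xi|\ge\tau'$ a.e.\ on $L$ and $|\lambda|\ge\tau'$ a.e.\ on $K$. Proposition \ref{prop:sub} yields
$$
\|\widetilde TF\|_2\lesssim R(\tau/R)^{-1/2-c}+R^{1-N}.
$$
Choosing $\varepsilon$ and then $N$ in terms of $c$, we obtain \eqref{eq:test}.

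\emph{Step 4: iteration.} Let $k_n$ be the kernel of $(\widetilde T^*\widetilde T)^n$, and let $F_n=k_n(\cdot\,;y',u')$. Then $F_{n+1}=\widetilde T^*\widetilde TF_n$. Each $F_n$ is an integral of a semialgebraic function, so \eqref{eq:test} applies to it, with a constant depending on $n$. Hence
$$
\|F_n\|_2\le C_n\tau^{C}\big(\|\widetilde T\|\tau^{-1/2-c/2}\big)^{n-1},
$$
where, here and below, the exponent $C$ is independent of $n$. By Cauchy--Schwarz, $|k_{n+1}|\lesssim\tau^C\sup_{y',u'}\|F_n\|_2$. Also $k_{n+1}$ is supported in $|y|,|y'|\le1$, $|u-u'|\le C_n\tau^{N_0}$. Schur's test gives
$$
\|\widetilde T\|^{2n+2}\le C_n\tau^C\big(\|\widetilde T\|\tau^{-1/2-c/2}\big)^{n-1}.
$$
For large $n$ this implies $\|\widetilde T\|\lesssim\tau^{-1/2-c/3}$. \qed

\section{Proof of the sublevel set estimate}\label{sec:sub}

\subsection{A Schur test}
We regard everything as a function of $(x,y)$. By \eqref{eq:pq},
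\begin{equation}\label{eq:grad}
\nabla_x\Theta=\bp-\zeta+\lambda\omega,\qquad\nabla_y\Theta=\bq+\xi-\lambda\omega .
\end{equation}
Set
$$
w=1+|\omega\cdot\nabla_x\Theta|=1+|\lambda-\zeta\cdot\omega| .
$$
Let $\mu_y$ be the measure $w\,dx$ on the fibre of $I$ over $y$. Let $\nu_z$ be the measure $\tau w^{-1}d\sigma(\omega)$ on the fibre of $I$ over $z=(x,r)$. Cauchy--Schwarz and polar coordinates give
\begin{equation}\label{eq:schur}
\|I'\|^2\lesssim\tau^{-1}\sup_y\mu_y(I')\,\sup_z\nu_z(I').
\end{equation}
Call $W\ge0$ \emph{admissible} if either $\sup_y\int W\,d\mu_y$ or $\sup_z\int W\,d\nu_z$ is $O(\log^2\tau)$. The \emph{basic} vector fields are the components of
\begin{gather}
w^{-1}\nabla_x,\qquad w^{-1}\,\nabla_x\Theta\wedge\nabla_x,\label{eq:By}\\
\tau^{-1}w\,v\wedge\nabla_y,\qquad(\tau+|\zeta|)^{-1}\zeta\wedge v\wedge\nabla_y .\label{eq:Bz}
\end{gather}
The fields \eqref{eq:By} annihilate functions of $y$, and the fields \eqref{eq:Bz} annihilate functions of $z$.

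\begin{lem}\label{lem:adm}
The measures $\mu_y$ and $\nu_z$ have mass $O(\log\tau)$. The functions
$$
\frac{|\nabla_x\Theta|}w,\quad\frac{|\xi|}{|\xi\wedge\omega|},\quad\frac{w|\nabla_y\Theta\wedge v|}\tau,\quad\Big(\frac{|\lambda|+|\zeta|}\tau\Big)^{\frac12},\quad\Big(\frac\tau{w+|\zeta\wedge\omega|}\Big)^{\frac12}
$$
are admissible. So is $\mathbf 1_{\{|h|\le\tau^j\}}|Dh|/(|h|+\tau^{-j})$, taken on the set where $h$ is $C^1$, for every definable $h$, basic $D$ and fixed $j$.
\end{lem}

\begin{proof}
On a line or a circle, $\Theta$ has $O(1)$ intervals of monotonicity. As $|\Theta|\le10$ on $I$, its variation within $I$ is $O(1)$. Using coordinate lines in $x$, we get the bound on $\mu_y$ and the first function. Using rays from $y$, we get the second, since $|\xi|/|\xi\wedge\omega|$ is integrable on the sphere. Using the orbits of the rotations $v\wedge\nabla_y$, we get the third.

Let $\Lambda=|\lambda|+|\zeta|\ge\tau$. The density of $t=\omega\cdot\zeta/|\zeta|$ is $c_d(1-t^2)^{(d-3)/2}$, so
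$$
\int_{S^{d-1}}w^{-1}d\sigma\lesssim\Lambda^{-1}\log\Lambda .
$$
This gives the bound on $\nu_z$ and the fourth function. If $w+|\zeta\wedge\omega|\le\theta\tau$ with $\theta\le\frac14$, then $|\zeta|\ge\tau/2$ and $1-t^2\le4\theta^2$. Since $d\ge4$, the density is $O(\theta)$ there. This set therefore has $\nu_z$-measure $O(\theta\log\tau)$, which gives the fifth function.

The last function is $|D\ell|$ a.e., where $\ell=\int_0^h\mathbf 1_{\{|t|\le\tau^j\}}(|t|+\tau^{-j})^{-1}dt$ is definable and $O(\log\tau)$. For the first fields in \eqref{eq:By} and \eqref{eq:Bz} we use the variation of $\ell$ on lines and circles. For the second field in \eqref{eq:By}, $w|D\ell|$ is the Jacobian of $(\Theta,\ell)$ in two of the variables $x_i$. The area formula applies, as each value has $O(1)$ nondegenerate preimages. The components of the second field in \eqref{eq:Bz} are rotations of angular speed at most one which preserve $w^{-1}d\sigma$, and we average over their orbits.
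\end{proof}

\subsection{Passage to a valued field}
Suppose that Proposition \ref{prop:sub} fails. Then for every $j$ some definable family contains data $(\tau,\ba,\phi,\psi)$ with $\tau$ arbitrarily large and $\|I\|\ge\tau^{-1/2-1/j}$.

An \emph{expression} is a formula built from rational numbers, $\tau$, the coefficients of $\ba$, and the components of $x,y,r,\phi,\psi,\xi,\zeta,|\zeta|,\lambda,w$, using ring operations, inversion and partial derivatives in $(x,y)$. For given data it is a definable function, which we set equal to zero where undefined. Enumerate the expressions.

In the $j$th family, remove from $I$ the sets $\{W>\tau^{3/j}\}$ for the functions $W$ of Lemma \ref{lem:adm}, with $h$ among the first $j$ expressions. By \eqref{eq:schur} and Chebyshev's inequality, the norms of these sets add up to $O_j(\tau^{-1/2-3/(2j)}\log^2\tau)$. So for suitable data with $\tau=\tau_j\ge j$, a set of positive measure remains. In it choose a point $(x^{(j)},y^{(j)})$ near which the first $j$ expressions are $C^2$ and of constant sign. Any given instance of the rules of calculus then holds at these points for large $j$. Along a subsequence,
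$$
\deg h=\lim_j\frac{\log|h(x^{(j)},y^{(j)})|}{\log\tau_j}\in[-\infty,\infty]
$$
exists for every expression $h$.

We write $h\preceq h'$, $h\prec h'$ and $h\asymp h'$ when $\deg h$ is respectively at most, less than and equal to $\deg h'$. For vectors and tensors we use the largest component. The expressions with $\deg<\infty$, modulo those with $\deg=-\infty$, form a valued field $\cF$. Let
$$
\cO=\{h\preceq1\},\qquad\fm=\{h\prec1\},\qquad\Bbbk=\cO/\fm .
$$
A bar denotes the residue in $\Bbbk$. Since our functions are real, a sum of squares in $\Bbbk$ vanishes only if all its terms do.

Call a vector field $D$, with expressions as coefficients, \emph{tame} if $Dh\preceq h$ whenever $\deg h<\infty$. A tame field induces derivations of $\cF$ and $\Bbbk$, and preserves every ideal of $\cO$. Tame fields are closed under sums, brackets and multiplication by expressions $\preceq1$. By the choice of our points, the basic fields are tame and
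\begin{equation}\label{eq:facts}
\begin{gathered}
\lambda\asymp\tau,\qquad\zeta\preceq\tau,\qquad\nabla_x\Theta\preceq w\preceq\tau,\qquad(\bq+\xi)\wedge v\preceq\tau/w,\\
\tau\preceq\xi\asymp\xi\wedge v,\qquad w\asymp\tau\ \text{ or }\ \zeta\wedge v\asymp\tau .
\end{gathered}
\end{equation}
In particular $\deg\xi<\infty$.

Let $\cD_y$ and $\cD_z$ be the $\cO$-spans of \eqref{eq:By} and \eqref{eq:Bz}. Thus $\cD_y$ annihilates $y,\xi$, and $\cD_z$ annihilates $x,r,\zeta,\lambda$. Write $\cD_yx=\{Dx:D\in\cD_y\}$, and similarly $\cD_zy$. Pairing the second fields in \eqref{eq:By} and \eqref{eq:Bz} with $\nabla_x\Theta\wedge a$ and $\zeta\wedge v\wedge b$, and using the first fields directly, we obtain the following.
\begin{itemize}
\item[(P1)] If $w\asymp1$, then $\cD_yx=\cO^d$. If $w\succ1$, then $v\cdot\nabla_x\Theta\asymp\nabla_x\Theta\asymp w$, and $\cD_yx$ contains every $a\in\cO^d$ orthogonal to $\nabla_x\Theta$. In both cases $\cD_yx+\cO v=\cO^d$.
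\item[(P2)] If $w\asymp\tau$, then $\cD_zy$ contains every $b\in\cO^d$ orthogonal to $v$. If $w\prec\tau$, it contains every $b\in\cO^d$ orthogonal to $v$ and $\zeta$.
\end{itemize}
Let $E=\{Dx:D\text{ tame}\}\subset\cO^d$ and define the ideal $\fj=\{c\in\cO:c\,\cO^d\subset E\}$.

\begin{lem}\label{lem:size}
We have $\bp,\bq\preceq\tau$ and $\xi\asymp\xi\cdot v\asymp\tau$. For $c\in\fj$ and $k\ge0$,
$$
c^{k+1}\nabla^kB(x)\preceq\tau,\qquad c^k\nabla_x^{k+1}\bq\preceq\tau .
$$
\end{lem}

\begin{proof}
By \eqref{eq:grad} and \eqref{eq:facts}, $\bp\preceq\tau$ and $\bq+\xi=\beta v+e$, where $\beta=\xi\cdot v/r^2$ and $e\preceq\tau$. Take $D\in\cD_z$ with $b=Dy\asymp1$; note that $b\perp v$. By \eqref{eq:id},
$$
b\cdot(b\cdot\nabla_x)\bq=b\cdot D\bp\preceq\tau .
$$
Write $b=D'x+c'v$ with $D'\in\cD_y$ and $c'\in\cO$. As $(v\cdot\nabla_x)\bq=-\bp$, we get $b\cdot D'\bq\preceq\tau$. But $b\cdot D'\bq=-\beta|b|^2+b\cdot D'e$, so $\xi\cdot v\preceq\tau$. For every $D'\in\cD_y$ we have $\xi\cdot D'x=-D'(\xi\cdot v)\preceq\xi\cdot v$. By (P1), $\tau\preceq\xi\preceq\xi\cdot v\preceq\tau$. Hence also $\bq\preceq\tau$.

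Differentiating $\zeta\cdot dx+\lambda\,dr=d\psi+\ba(x)\cdot dx$, we find $B=d\zeta\wedge dx+d\lambda\wedge dr$. Evaluating on two tame fields gives $a\cdot B(x)a'\preceq\tau$ for $a,a'\in E$. Since $E+\cO v=\cO^d$ and $cv\in E$, it follows that $cB(x)\preceq\tau$. On polynomials in $x$, the operator $c\,\partial_{x_i}$ agrees with a tame field. This gives the bound for $\nabla^kB$.

Finally, (P1) shows that $\nabla_xh\preceq\max(h,\cE h)$ for a polynomial $h(x,y)$. Therefore $\nabla_x^{k+1}h\preceq\max(\nabla^k_xh,\nabla^k_x\cE h)$. Using \eqref{eq:id} and induction, we get first $c^k\nabla_x^k\bp\preceq\tau$ and then $c^k\nabla_x^{k+1}\bq\preceq\tau$.
\end{proof}

From now on $\bar\xi,\bar\zeta,\bar\lambda$ denote the residues of $\xi/\tau,\zeta/\tau,\lambda/\tau$. We will use repeatedly the following standard fact. If derivations vanishing on a subfield take $l$ linearly independent values on a vector, then that vector has transcendence degree at least $l$ over the subfield.

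\subsection{Large magnetic fields}\label{sub:large}
Assume that some coefficient of $B$ is $\succ\tau$. We derive a contradiction in three steps.

\emph{Step 1: the centres lie on a fixed hypersurface.} By Lemma \ref{lem:size}, $\fj\subset\fm$. Hence $w\succ1$ by (P1), and we may assume $\partial_{x_d}\Theta\asymp w$. The fields
$$
D_i=\partial_{x_i}-\frac{\partial_{x_i}\Theta}{\partial_{x_d}\Theta}\,\partial_{x_d},\qquad i<d,
$$
belong to $\cD_y$. Let $\cD_0\supset\cD_z$ consist of the tame fields annihilating $x_1,\dots,x_{d-1}$. If $D\in\cD_0$, then $(Dx_d)e_d$ and all $D_ix$ lie in $E$, so $Dx_d\in\fj$. Also $[D,D_i]\in\cD_0$. By induction on the length of the word, $DD_{i_1}\cdots D_{i_k}x_d\in\fj$ for all $D\in\cD_0$. Thus the formal series $x(t)=\exp(\sum t_iD_i)x$ satisfies
\begin{equation}\label{eq:vert}
Dx(t)\in\fj[[t]]\,e_d,\qquad D\in\cD_z,
\end{equation}
where $D$ acts on the coefficients.

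Let $\bar B\ne0$ be the residue of $B$ divided by its largest coefficient. In Steps 1 and 2, $\bar\bp$ and $\bar\bq$ denote the polynomials \eqref{eq:pq} for $\bar B$, evaluated at $(X,\bar y)$ with $X$ an indeterminate, and $\cE=(X-\bar y)\cdot\nabla_X$. By Lemma \ref{lem:size} they vanish at $X=\bar x$. Applying $\exp(\sum t_iD_i)$, we see that they vanish at $X=\bar x(t)$. Moreover $\bar\bq\ne0$, by \eqref{eq:id} and \eqref{eq:cartan}.

The polynomials in $\Bbbk[X]$ vanishing at $\bar x(t)$ thus form a nonzero prime ideal. It contains no nonzero polynomial in $X_1,\dots,X_{d-1}$, so it is generated by an irreducible $F$, which we normalise to have one coefficient equal to $1$. By \eqref{eq:vert} the ideal is stable under $\cD_z$. Hence $\cD_z$ annihilates the coefficients of $F$.

We note that $F\nmid\cE F$. Indeed, $\bar v$ and the $D_i\bar x$ form a basis by (P1). If $F\mid\cE F$, then $\nabla F(\bar x(t))$ is orthogonal to $\bar y-\bar x(t)$ and to all $\partial_{t_i}\bar x(t)$. It therefore vanishes, so $F\mid\nabla F$, which is absurd.

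\emph{Step 2: the hypersurface is a hyperplane.} Put $n=\zeta/\tau$ if $w\prec\tau$. Otherwise let $n$ be a coordinate vector with $n\wedge v\asymp1$. Let $\cD_1$ consist of the $D\in\cD_z$ with $n\cdot Dy=0$, and let $\Bbbk_1\subset\Bbbk$ be the subfield they annihilate. It contains the coefficients of $F$ and $\bar B$, and those of the quadric
$$
\Omega=\{Y:\ |Y-\bar x|^2=\bar r^2,\ \bar n\cdot Y=\bar n\cdot\bar y\}.
$$
The form $|\cdot|^2$ is nondegenerate on $\bar n^\perp$, which has dimension at least three. So $\Omega$ is absolutely irreducible, and degrees add in its coordinate ring. By (P2), $\bar y$ has transcendence degree $d-2$ over $\Bbbk_1$. Thus $\Bbbk_1[\bar y]=\Bbbk_1[\Omega]$.

Write $\bar B=F^kM$ and $\bar\bq=F^l\mathbf g$, with $M$ and $\mathbf g$ not divisible by $F$. Here $M$ has coefficients in $\Bbbk_1$, and $\mathbf g$ has coefficients in $\Bbbk_1[\bar y]$. Since $F$ divides $\bar\bq$ and $\cE\bar\bq=\bar\bp$, we have $l\ge2$. By \eqref{eq:id},
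$$
F^kM(X)(\bar y-X)\equiv l(l-1)F^{l-2}(\cE F)^2\mathbf g\pmod{F^{l-1}} .
$$
Hence $l-2\ge k$. Let $\mathbb K$ be the fraction field of $\Bbbk_1[X]/(F)$. Dividing by $F^k$, we find that in $\mathbb K[\Omega]$ the affine function $M(X)(Y-X)$ of $Y$ is divisible by the square of $\nabla F(X)\cdot(Y-X)$.

If the latter function is not constant on $\Omega$, degrees force $M(X)(Y-X)=0$ on $\Omega$. Then the skew matrix $M$ annihilates the hyperplane $\bar n^\perp$ and so vanishes over $\mathbb K$, contrary to $F\nmid M$. Therefore $\nabla F\wedge\bar n$ is divisible by $F$, hence zero. Since $F$ is irreducible and vanishes at $\bar x$, it is a multiple of $\bar n\cdot(X-\bar x)$. In particular the $D_i\bar x$ span $\bar n^\perp$, and $\bar n\cdot\bar v\ne0$.

\emph{Step 3: ranks.} Choose $D\in\cD_1$ and $i<d$ so that $a=D_i\bar x$ satisfies $a\cdot D\bar y\ne0$. Let now $t,t'$ be scalar indeterminates, and put $x(t)=e^{tD_i}x$, $y(t')=e^{t'D}y$ and $\bar\xi(t')=e^{t'D}\bar\xi$. By Step 2, $\bar x(t)=\bar x+ta$.

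Consider the ring homomorphism $\Pi=e^{t'D}e^{tD_i}:\cF\to\cF[[t,t']]$. All coefficients of $\Pi h$ are $\preceq h$. We have $\Pi y=y(t')$, and by \eqref{eq:vert}, $\Pi x=x(t)+\epsilon e_d$ with $\epsilon\in\fj[[t,t']]$. By Taylor's formula,
$$
\bq(x(t),y(t'))=\Pi\bq+\sum_{k\ge1}\frac{(-\epsilon)^k}{k!}\,\Pi(\partial_{x_d}^k\bq).
$$
By Lemma \ref{lem:size} and $\fj\subset\fm$, every coefficient of the sum is $\prec\tau$. Since $w\succ1$, \eqref{eq:facts} gives $\bq+\xi-(\xi\cdot v)v/|v|^2\prec\tau$. Hence $\tau^{-1}\bq(x(t),y(t'))$ has coefficients in $\cO$ and residue
$$
\frac{\bar\xi(t')\cdot V}{|V|^2}\,V-\bar\xi(t'),\qquad V=\bar y(t')-\bar x-ta .
$$

Say that a series in $t,t'$ has finite rank if its matrix of coefficients does. A polynomial in $x(t)$ and $y(t')$ has finite rank. This property passes to residues, as it is expressed by the vanishing of minors. Since $\bar n\cdot V=\bar n\cdot\bar v$ is a nonzero constant, $\bar\xi(t')\cdot V/Q$ has finite rank, where $Q(t,t')=|V|^2$.

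On the other hand, $Q(t,0)$ is a quadratic polynomial without roots in $\Bbbk$, because it is a sum of squares and $V\ne0$. So it is irreducible. The polynomials $\bar\xi\cdot(\bar v-ta)$ and $\partial_{t'}Q(t,0)=-2t\,a\cdot D\bar y$ are nonzero and of degree at most one. Hence the $k$th $t'$-derivative of $\bar\xi(t')\cdot V/Q$ at $t'=0$ has denominator exactly $Q(t,0)^{k+1}$. These derivatives are linearly independent, a contradiction.

\subsection{An algebraic lemma}
In this subsection $\cN=\{V:V\cdot V=0\}$ is the null cone, and $x,y$ are vectors over an arbitrary field extension.

\begin{lem}\label{lem:alg}
Let $B$ be a closed polynomial $2$-form over an algebraically closed field $\Bbbk_0$ of characteristic zero. There are no vectors $x,y,\eta$ over an extension of $\Bbbk_0$ such that $\eta\ne0$, $(\eta+\bq(x,y))\wedge v=0$, and:
\begin{itemize}
\item[(a)] $x$ has transcendence degree at least $d-1$ over $\Bbbk_0(y,\eta)$;
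\item[(b)] either $y$ has transcendence degree $d$ over $\Bbbk_0$, or it has transcendence degree at least $d-2$ over $\Bbbk_0(x,v\cdot v,\eta+\bp+\bq)$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose they exist, and let $W(V)=(\eta+\bq(y-V,y))\wedge V$. The linear part of $W$ is $\eta\wedge V$, so the zero set of $W$ has dimension at most one at $0$. By (a), the locus of $v$ over the algebraic closure of $\Bbbk_0(y,\eta)$ is an irreducible hypersurface $\{P=0\}$, with $P\mid W$ and $P(0)\ne0$. In particular $B\ne0$.

This hypersurface misses $\cN$. Indeed, at a common point $\eta+\bq$ is a multiple of $V$, so $\eta\cdot V=0$. A nonempty intersection has dimension at least $d-2$. It would then contain a component of the cone $\cN\cap\eta^\perp$, and hence $0$. As $\cN$ is a union of lines through $0$, we conclude that $P$ is constant on $\cN$.

Let $B_*$ be the top homogeneous part of $B$, of degree $e$. The top part of $W$ is a nonzero multiple of $B_*(V)V\wedge V$. This is not zero, by \eqref{eq:cartan} and $B_*(V)V\perp V$. The top part $P_*$ of $P$ divides it, so we may normalise $P$ to have $P_*\in\Bbbk_0[V]$. Let $e'$ be the degree of $P$.

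We now homogenise. Let $B^\epsilon=\epsilon^eB(\cdot/\epsilon)$, a polynomial in $\epsilon$ with $B^0=B_*$, and define $\bp^\epsilon,\bq^\epsilon,W^\epsilon$ accordingly. For a new transcendental $\epsilon$, let $\cL$ be the locus over $\Bbbk_0$ of
$$
\big(\epsilon,\ \epsilon y,\ \epsilon^{e+1}\eta,\ \epsilon^{e'}P(\cdot/\epsilon)\big).
$$
We denote the points of $\cL$ again by $(\epsilon,y,\eta,P)$. At each of them $P$ has top part $P_*$, is constant on $\cN$ and divides $W^\epsilon$, since these are closed conditions. By scaling, $(0,0,0,P_*)\in\cL$. Thus
$$
\cL_0=\cL\cap\{\epsilon=0,\ P(0)=0\}
$$
is nonempty, of dimension at least $\dim\cL-2$.

At a point of $\cL_0$, both $P$ and $W^0$ vanish on $\cN$. The linear part of $W^0$ shows that $\eta=0$, and then $P$ is one of finitely many divisors of $W^0$. So the projection $L_0$ of $\cL_0$ to the variable $y$ has the same dimension as $\cL_0$, and
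\begin{equation}\label{eq:null}
\bq^0(y-V,y)\wedge V=0,\qquad y\in L_0,\ V\in\cN .
\end{equation}

We claim that $\dim L_0\ge d-1$. In the first case of (b) this holds because $\dim\cL\ge d+1$. In the second case consider the hypersurface $\mathcal I=\{P(V)=0\}$ in $\cL\times\mathbb A^d$. All its fibres over $\cL$ have dimension $d-1$, so every component dominates $\cL$. The generic fibre is irreducible, hence so is $\mathcal I$. By (b), the morphism
$$
\big(\epsilon,\ y-V,\ V\cdot V,\ \eta+(\bp^\epsilon+\bq^\epsilon)(y-V,y)\big)
$$
on $\mathcal I$ has generic fibre of dimension at least $d-2$. The same is then true of all its nonempty fibres. Since $\mathcal I\cap\{\epsilon=0,\ V\cdot V=0\}=\cL_0\times\cN$, the nonempty fibres of $y-V$ on $\cL_0\times\cN$ have dimension at least $d-2$. Therefore
$$
d-1\le\dim(L_0-\cN)\le\dim L_0+1 .
$$
In particular $\dim L_0\ge1$. No nonzero vector lies in all the tangent spaces $V^\perp$ of $\cN$, so $\dim(L_0-\cN)=d$. The claim follows.

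Thus \eqref{eq:null} holds on an irreducible hypersurface $\{F=0\}$. Write $B_*=F^kM$ with $F\nmid M$, and choose a smooth point $y$ of this hypersurface with $M(y)\ne0$. The lowest order term of \eqref{eq:null} gives $(\nabla F(y)\cdot V)^kM(y)V\wedge V=0$ on $\cN$. So every null vector is an eigenvector of $M(y)$. As $\cN$ is irreducible and spans the space, $M(y)$ is a scalar. Being skew, it is zero, a contradiction.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:sub}}
By Subsection \ref{sub:large}, all coefficients of $B$ are $\preceq\tau$. Let now $\bar B,\bar\bp,\bar\bq$ and $\Delta$ be the residues of $B/\tau$, $\bp/\tau$, $\bq/\tau$ and $\nabla_y\Theta/\tau$. Let $\Bbbk_0$ be the algebraic closure of the field generated by the coefficients of $\bar B$. We will find $\eta$ such that $\bar x,\bar y,\eta$ contradict Lemma \ref{lem:alg}.

Let $\Bbbk_y$ be the subfield of $\Bbbk$ annihilated by $\cD_y$. It contains $\bar y$, $\bar\xi$ and the coefficients of $\bar B$. By (P1), $\bar x$ has transcendence degree at least $d-1$ over $\Bbbk_y$, and $d$ if $w\asymp1$.

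Let $U\subset\Bbbk^d$ be the orthogonal complement of $\{D\bar y:D\text{ tame}\}$. It is stable under $\cD_y$, because $D'Dy=[D',D]y$ for $D'\in\cD_y$. If $\bar v\in U$, then $U=\Bbbk^d$ by (P1), which contradicts (P2). So $\bar v\notin U$. By (P2) again, $\dim U\le1$, and $U=0$ if $w\asymp\tau$. By stability, $U$ is spanned by a vector over $\Bbbk_y$.

If $w\asymp\tau$, take $\eta=\bar\xi$. Then $(\eta+\bar\bq)\wedge\bar v=0$ by \eqref{eq:facts}, and (a) holds. Since $U=0$, the first alternative of (b) holds.

If $w\prec\tau$, take $\eta=\bar\xi-\Delta=\bar\lambda\bar\omega-\bar\bq$. Then $\eta\cdot\bar\omega=\bar\lambda\ne0$ and $(\eta+\bar\bq)\wedge\bar v=0$. By \eqref{eq:grad} and \eqref{eq:facts}, $\eta+\bar\bp+\bar\bq=\bar\zeta$, so (P2) gives the second alternative of (b). For every tame $D$,
$$
Dy\cdot\nabla_y\Theta=D\Theta-Dx\cdot\nabla_x\Theta\preceq w\prec\tau,
$$
so $\Delta\in U$. If $w\succ1$, then $\Delta$ is parallel to $\bar v$ by \eqref{eq:facts}. Hence $\Delta=0$, $\eta=\bar\xi$, and (a) holds. If $w\asymp1$, then $\eta$ has transcendence degree at most one over $\Bbbk_y$, and (a) holds again.

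In every case we contradict Lemma \ref{lem:alg}. This proves Proposition \ref{prop:sub}, and with it Theorem \ref{thm:mag}. \qed

\section{The continuity property of the spherical means}\label{sec:cont}

Let $G_d$ be the free metabelian group of step $s$ with generators $X_1,\dots,X_d$, $d\ge4$. It is stratified. Let $|\cdot|$ be a homogeneous norm and let $\pi(g)f=f(\cdot\,g)$. We need the following known counterpart of \cite[Proposition 3.1]{BHRT}.

\begin{lem}\label{lem:cont}
There is $\gamma>0$ such that $\|A_r(1-\pi(g))\|_{L^2\to L^2}\lesssim(|g|/r)^\gamma$ on $G_d$.
\end{lem}

\begin{proof}
By dilation we may take $r=1$. The sphere is connected and real analytic, and the products $\exp(\omega\cdot X)\exp(\omega'\cdot X)$ generate $G_d$. By the results of Ricci and Stein \cite{RS2}, see also \cite{GHW}, some convolution power $\sigma^{*2^n}$ has a density $h$ with $\|h-\pi(g)h\|_1\lesssim|g|^{\gamma'}$, $\gamma'>0$. So $J=1-\pi(g)$ satisfies $\|A_1^{2^n}J\|\lesssim|g|^{\gamma'}$. As $A_1$ is self-adjoint, $\|A_1^kJ\|^2\le2\|A_1^{2k}J\|$. Applying this $n$ times proves the lemma.
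\end{proof}

\section{Boundedness properties for the full maximal function}\label{sec:bound}

The passage from a single scale to all scales is standard; compare \cite{MS,RyS}. We work with continuous compactly supported functions. The maximal inequality extends to Borel functions by means of lower semicontinuous majorants.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first work on $G_d$, with coordinates $g=\exp(u)\exp(x\cdot X)$, $u\in[\fg,\fg]$. Since $[\fg,\fg]$ is abelian, left translation by $[G_d,G_d]$ is translation in $u$. So $X_i=\partial_{x_i}+\mathbf b_i(x)\cdot\nabla_u$, with polynomials $\mathbf b_i$ of degree less than $s$. At the $u$-frequency $\eta$, the operator $A_r$ is $\cA_r$ with $\ba_i=\eta\cdot\mathbf b_i$. By Plancherel's theorem, the estimate of Theorem \ref{thm:mag} holds for $A_r$ on $L^2(G_d)$. We may assume $c<\frac12$.

Let $\vartheta\in C_c^\infty((-\frac14,\frac14))$ have integral one, and put $\vartheta_j=2^j\vartheta(2^j\cdot)$. For $1\le r\le2$ define, with convolution in $r$,
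$$
T_0f=\vartheta_0*Af,\qquad T_jf=(\vartheta_j-\vartheta_{j-1})*Af\quad(j\ge1).
$$
Both $T_j$ and $2^{-j}\partial_rT_j$ have norm $O(2^{-j(1/2+c)})$ from $L^2(G_d)$ to $L^2(G_d\times[1,2])$. Let $T_{j,k}$ be the same operator with $A_{2^kr}$ in place of $A_r$, and let
$$
\mathcal M_jf=\sup_{k\in\mathbb Z}\sup_{1\le r\le2}|T_{j,k}f| .
$$
Then $\Mf f\le\sum_j\mathcal M_jf$.

For $j\ge1$ the kernel $\vartheta_j-\vartheta_{j-1}$ has mean zero. So $T_{j,k}^*$ is an average of operators $\pi(g)-1$ with $|g|\lesssim2^k$. By Lemma \ref{lem:cont},
$$
\|T_{j,k}T^*_{j,k'}\|\lesssim\min\big(2^{-j(1+2c)},2^{-\gamma|k-k'|}\big).
$$
Hence $\sum_k\|T_{j,k}f\|_2^2\lesssim j2^{-j(1+2c)}\|f\|_2^2$, and likewise for $2^{-j}\partial_rT_{j,k}$. The inequality $\sup|h|^2\le\int|h|^2+2\int|hh'|$ on $[1,2]$ gives
$$
\|\mathcal M_j\|_{L^2\to L^2}\lesssim j^{1/2}2^{-cj}.
$$

For all $j\ge0$ we have $\|\mathcal M_j\|_{L^\infty\to L^\infty}\lesssim1$. Also $\mathcal M_jf\lesssim2^j\int M_\omega f\,d\sigma(\omega)$, where $M_\omega$ is the Hardy--Littlewood maximal operator along $\exp(\R\,\omega\cdot X)$. So $\mathcal M_j$ has norm $O(2^j)$ on every $L^q$, $q>1$. By interpolation, the norms of $\mathcal M_j$ on $L^p$ are summable for $\frac{2+2c}{1+2c}<p<\infty$. The case $p=\infty$ of the theorem is trivial.

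Let $p_s=\frac{2+2c}{1+2c}$, with the $c$ obtained for $d=4$. By transference \cite{Ca,CW}, the maximal inequality on $G_4$ holds with the same constant for every measure preserving action of $G_4$. Now let $G$ and $X_1,\dots,X_d$ be as in the theorem. Each orthonormal $4$-frame in $\R^d$ defines a homomorphism $G_4\to G$, and so an action of $G_4$ on $G$, or on any space where $G$ acts. The measure $\sigma$ is the average, over all frames, of the normalised measures on the corresponding great $3$-spheres. Minkowski's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:erg}]
We may assume $G=G_d$. The invariant functions, together with the functions $h=(1-\pi(g))f$ with $f$ bounded, span a dense subspace of $L^p$. By the maximal inequality it suffices to show that $A_rh\to0$ almost everywhere. On $G_d$, the preceding estimates and Lemma \ref{lem:cont} give
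$$
\Big\|\sup_{1\le r\le2}|A_r(1-\pi(g))f|\Big\|_2\lesssim\sum_{j\ge0}\min\big(2^{-cj},2^{j/2}|g|^\gamma\big)\|f\|_2\lesssim|g|^{\gamma''}\|f\|_2
$$
for some $\gamma''>0$. By dilation and transference, $\sup_{2^k\le r\le2^{k+1}}|A_rh|$ has $L^2$ norm $O(2^{-k\gamma''})$. This is summable over $k\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $k=s-4$. Choose a polynomial $Q$ of degree at most $k+4$ with $Q(t)=O(t^{k+2})$ at $0$ and $Q(t)=1+O((t-1)^3)$ at $1$. On $\R^{d+1}$, with coordinates $(x_1,x',u)$, the fields
$$
X_1=\partial_{x_1}-\tfrac12|x'|^2Q'''(x_1)\,\partial_u,\qquad X_i=\partial_{x_i}\quad(i\ge2)
$$
preserve Lebesgue measure and generate a metabelian algebra of step at most $s$. By transference, it suffices to test the maximal operator of this action.

Along a line with direction $\omega$, the function $h=\frac12|x'|^2$ is quadratic in $x_1$, with $h''=\omega_1^{-2}-1$. Also $Q'''h=(Q''h-Q'h'+Qh'')'$. So for $\omega_1\ge\frac12$ and bounded $x,r$, the flow of $\omega\cdot X$ for time $r$ changes $u$ by
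$$
1-\omega_1^{-2}+O\big(|x_1|^k+|x_1+r\omega_1-1|\big).
$$
Let $f$ be the indicator function of $\{|x_1-1|\le C\delta,\ |x'|\le C,\ |u|\le C\delta\}$. For $|x_1|\le\delta^{1/k}$, $|x'|\le1$ and $1\le u\le2$, take $r=(1-x_1)\sqrt{1+u}$. If $|\omega_1-(1+u)^{-1/2}|\le\delta$, the flow ends in the support of $f$. Thus $\Mf f\gtrsim\delta$ on a set of measure $\gtrsim\delta^{1/k}$, while $\|f\|_p^p\lesssim\delta^2$. Letting $\delta\to0$ gives $p+\frac1k\ge2$.
\end{proof}

\end{document}
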